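# Exotic pairs of toric manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every sufficiently large even complex dimension we construct smooth projective toric varieties that are homeomorphic but not diffeomorphic. We also construct pairs that are homotopy equivalent but not homeomorphic. This answers two questions of Masuda and Suh.

## 1. Introduction

A *toric manifold* is a smooth complete complex toric variety. Masuda and Suh [MS] asked:

- Are two toric manifolds diffeomorphic if they are homeomorphic? (Problem 4)
- Are they homeomorphic if they are homotopy equivalent? (the homotopy version of Problem 1)

**Previous results.** Both answers are positive in complex dimension at most 2 (see [MS]), for Picard number 2 [CMS], for Bott manifolds [CHJ], and for toric Fano manifolds of dimension at most 4 [HKM, C]. Equivariantly homotopy equivalent quasitoric manifolds are diffeomorphic [MP, W2]. Wiemeler [W1] found counterexamples in the much larger class of torus manifolds. Recently Fu, Gong, Ivanov and Li [FGIL] found toric manifolds with isomorphic cohomology rings that are not homotopy equivalent. Since their examples have different homotopy types, they leave both questions open.

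We answer both negatively.

**Theorem A.** For every sufficiently large even $n$, there are two projective toric manifolds of complex dimension $n$ and Picard number $12$ that are homeomorphic but not diffeomorphic.

**Theorem B.** For every sufficiently large even $n$, there are two projective toric manifolds of complex dimension $n$ and Picard number $8$ that are homotopy equivalent but not homeomorphic.

Maps are not required to preserve orientations or torus actions. We do not estimate the smallest possible $n$.

**Method.** We start from two ideas of Higashitani, Kurimoto and Masuda [HKM]. First, changing signs of ray vectors, which amounts to conjugating coordinates, does not change the smooth manifold. Second, degree-two classes with vanishing square control the isomorphisms of cohomology rings.

We conjugate *on one side of a separating real hypersurface only*. The result is again toric, and the regluing is twisted by the generator of $\pi_8(SO)$ or $\pi_{16}(SO)$. Square-vanishing classes and zero products show that no homeomorphism can avoid this twist, which we then detect by bordism.

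The use of $S^1$-equivariant self-maps of spheres to build homotopy equivalences goes back to Schultz; see [BKS]. Lemma 5.1 is a form of the observation behind Mahowald's root invariant.

**Conventions.** Let $L_y$ denote the complex line bundle with first Chern class $y$. On a finite complex with only even cells, $\operatorname{ch}$ is injective and $K^{-1}=0$. In particular, stable complex isomorphisms of bundles are then unique up to homotopy.

Throughout, $m\in\{4,8\}$. Let $\gamma$ generate $\pi_{2m}(SO)=\mathbb Z/2$, and let $\rho$ be the image under $J$ of a generator of $\pi_{2m-1}(SO)$. Put
$$j=J(\gamma)=\eta\rho\in\pi^s_{2m}.$$
Then $j\ne0$ by [A, Theorem 1.1], and $j=\eta\sigma$ if $m=4$. Both $\pi_8^s$ and $\pi_{16}^s$ are $(\mathbb Z/2)^2$ [T], so signs in these groups can be ignored.

## 2. The manifolds

Let $Z=(\mathbb CP^1)^m$, with $H^*(Z)=\mathbb Z[x_1,\dots,x_m]/(x_i^2)$. Put $x=x_1$ and $z=x_1\cdots x_m$. Give $Z$ the product stable framing.

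For $y=\sum n_ix_i$, the sum of $e^y$ over all $2^m$ sign changes of the $n_i$ is $2^m$. Hence every element of $K(Z)$ is stably a sum of line bundles. Applying this to $\prod(L_{x_i}-1)$ gives a sum of line bundles $V_0$ with $\operatorname{ch}V_0=\operatorname{rk}V_0+z$. Set
$$V=V_0\oplus(L_{-2x}\oplus L_{-x}\oplus L_x\oplus L_{2x})^{\oplus r}\oplus\mathbb C^{r'}=\bigoplus_{i=1}^cL_{v_i},$$
where $r'\ge r$ and the rank $c$ is even. The integer $r$ will be large, depending only on $m$. Every sufficiently large even $c$ occurs, and
$$\operatorname{ch}V=c+z .$$

Let $Y$ be the blow-up of the bundle of lines $P(V\oplus\mathbb C)$ along the zero section of $V$. Let $P_+$ be the hyperplane at infinity and $P_-$ the exceptional divisor. Both are copies of $P(V)$. For a sign $s=\pm$, put $a_s=s[P_s]\in H^2(Y)$. Then $a_s$ restricts to $c_1(\mathcal O(1))$ on $P_s$ and to $0$ on $P_{-s}$.

Put
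$$(p_+,p_-)=(2x,\,x),\qquad (p'_+,p'_-)=(2x,\,-x).$$
Choose indices $i_s$ with $v_{i_s}=-p_s$. The corresponding summand defines a section $Z_s\subset P_s$, on which $a_s=p_s$.

**Definition.** $X$ is the blow-up of $Y$ along $Z_+\sqcup Z_-$. The manifold $X'$ is defined in the same way using $p'_\pm$, with the same $Z_+$.

Primes will denote objects attached to $X'$. All centres are torus invariant. Thus $X$ and $X'$ are projective toric manifolds of dimension $m+c$ and Picard number $m+4$.

Let $e_\pm$ be the classes of the two new exceptional divisors. The vertical tangent bundle $T^vX$ of $X\to Z$ is stably the sum of the line bundles of the invariant divisors that dominate $Z$. Their classes are
$$a_++a_-+v_i-\sum_{s:\,i\ne i_s}e_s\quad(1\le i\le c),\qquad sa_s-e_s,\qquad e_s\quad(s=\pm).\tag{1}$$
The framing of $Z$ identifies $TX$ and $T^vX$ as stable real bundles.

**Lemma 2.1.** Let $g:X'\to X$ be a homeomorphism and $\psi=g^*$. Then $\psi$ preserves $H^*(Z)$, and $\psi(z)=z$. There are signs $\varepsilon_s$ such that
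$$\psi(a_s)=\varepsilon_sa'_s,\qquad \psi(p_s)=\varepsilon_sp'_s,\qquad \psi(e_s)=\pm e_s',\qquad \varepsilon_+=-\varepsilon_- .$$

*Proof.* Let $\mathcal T=\{a_+,a_-,e_+,e_-\}$. By Leray–Hirsch,
$$H^2(X)=H^2(Z)\oplus\bigoplus_{t\in\mathcal T}\mathbb Zt,\qquad H^4(X)=H^4(Z)\oplus\bigoplus_{t\in\mathcal T}\bigl(H^2(Z)t\oplus\mathbb Zt^2\bigr).$$
For distinct $t_1,t_2\in\mathcal T$ we have
$$\bigl(t_1-p(t_1,t_2)\bigr)\bigl(t_2-p(t_2,t_1)\bigr)=0,\tag{2}$$
where $p(a_s,e_s)=p_s$ and all other $p(t_1,t_2)$ vanish. By the description of $H^4(X)$, these are the only classes in $H^2(Z)$ for which (2) holds.

The square-vanishing classes in $H^2(X)$ are the multiples of the individual $x_i$, and likewise for $X'$. So $\psi$ permutes the $\pm x_i$. Modulo the $x_i$, the classes $\pm t$ are exactly the primitive degree-two classes whose annihilator in degree two has rank $3$. Hence
$$\psi(t)=\varepsilon_t\pi(t)+\lambda_t$$
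for a bijection $\pi:\mathcal T\to\mathcal T'$, signs $\varepsilon_t$, and classes $\lambda_t\in H^2(Z)$. Uniqueness in (2) gives
$$\psi\bigl(p(t_1,t_2)\bigr)=\varepsilon_{t_1}\,p'(\pi t_1,\pi t_2)+\lambda_{t_1}.$$

Fix $t_1$. Among the three choices of $t_2$, at least one makes both $p(t_1,t_2)$ and $p'(\pi t_1,\pi t_2)$ vanish. So $\lambda_{t_1}=0$. The two nonzero values of $p$ have different divisibility, so $\pi(t)=t'$ for all $t$, and $\psi(p_s)=\varepsilon_sp'_s$. Thus $\varepsilon_+x=\psi(x)=-\varepsilon_-x$.

Finally, let $Z_0\subset V\setminus0\subset X$ be a nonzero constant section of a trivial summand. Restriction to $Z_0$ is the quotient by the ideal $(\mathcal T)$, and $\psi$ carries this ideal to $(\mathcal T')$. On $Z_0$ we have $\operatorname{ch}(TX\otimes\mathbb C)=2(m+c)+2z$, and the same holds for $X'$. Novikov's theorem on rational Pontryagin classes gives $\psi(z)=z$. ∎

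An automorphism of a real bundle over $Z$ has a stable class in $[Z,O]=KO^{-1}(Z)$.

**Lemma 2.2.** Up to a constant in $\pi_0(O)$, every antilinear stable automorphism of $V$ has class $Z\to S^{2m}\xrightarrow{\gamma}O$, where the first map has degree one.

*Proof.* Two such automorphisms differ by a complex linear one, so it suffices to check one of them. Complexification $\widetilde{KO}(S^{2m})\to\widetilde K(S^{2m})$ is an isomorphism because $8\mid 2m$. So $V$ is stably the pull-back of $U\otimes\mathbb C$, where $U$ represents a generator of $\widetilde{KO}(S^{2m})$. Conjugation on $U\otimes\mathbb C$ is $\mathrm{id}_U\oplus(-\mathrm{id}_U)$, whose class is $\eta\cdot[U]$. By Bott periodicity, the reduced part of this class is $\gamma$. ∎

## 3. Constructing the equivalences

**Proposition 3.1.** For large $r$, the manifolds $X$ and $X'$ are homotopy equivalent. If $m=8$, they are homeomorphic.

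### Equivariant maps of spheres

Let $F_\ell$ be the monoid of $S^1$-equivariant self-maps of the unit sphere of $\mathbb C^\ell$. It is the space of sections of an $S^{2\ell-1}$-bundle over $\mathbb CP^{\ell-1}$, so it is connected. Becker and Schultz [BS] (see also [MMM]) proved that
$$\operatorname{colim}_\ell F_\ell\simeq Q(\Sigma\mathbb CP^\infty_+).$$
They also proved that forgetting equivariance induces the circle transfer $\pi^s_*(\Sigma\mathbb CP^\infty_+)\to\pi_*^s$. On the bottom cell $S^1$, the transfer is $\eta$.

Take the class $\rho$ on the bottom cell. For large $\ell$ it gives $\gamma'\in\pi_{2m}(F_\ell)$ with these properties:

1. Nonequivariantly, $\gamma'$ is homotopic to $\gamma:S^{2m}\to SO(2\ell)$ as a family of self-maps of the sphere.
2. $\gamma'$ has finite order.
3. If $m=8$, the Hurewicz image of $\gamma'$ in $H_{16}(F_\ell;\mathbb Z/2)$ is zero.

To see the last property, note that in the colimit $\gamma'$ factors as
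$$\Sigma S^{15}\to\Sigma SO\to\Sigma QS^0\to QS^1\to Q(\Sigma\mathbb CP^\infty_+).$$
The first map is zero in reduced mod 2 homology. Indeed, $H^*(SO;\mathbb Z/2)$ is generated by suspended Stiefel–Whitney classes, and $w_{16}$ vanishes on every vector bundle over $S^{16}$ [M].

### The homotopy equivalence

Assume $r\geq\ell$, and fix a sum $\mathbb C^\ell$ of trivial summands of $V$. An element of $F_\ell$ extends radially to a norm-preserving $\mathbb C^*$-equivariant self-map of $\mathbb C^\ell$.

In the Cox quotient presentation of $X$, the $\ell$ corresponding coordinates have the same weight, by (1). The open set being divided is $GL_\ell$-invariant. So $F_\ell$ acts continuously on $X$ over $Z$. On $V\setminus0$, it acts on the summand $\mathbb C^\ell$ and fixes the other coordinates.

Give $V$ a direct sum Hermitian metric. Decompose $X$ into a piece $X_{\rm in}$ lying over $\{|v|\le1\}$, the shell $\{1\le|v|\le2\}$, and the remaining piece $X_{\rm out}$. Do the same for $X'$, so that $X_{\rm out}=X'_{\rm out}$.

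The family $Z\to S^{2m}\xrightarrow{\gamma'}F_\ell$ defines a self-map $\Gamma$ of the pair $(X_{\rm in},S(V))$ over $Z$. It is a fibre homotopy equivalence, with inverse given by $-\gamma'$.

Write $V=V_1\oplus L_{-x}\oplus L_x$, where the last two summands define $Z_-$ and $Z'_-$. The bundles $V_1$ and $\overline V_1$ have the same Chern character and are in the stable range, so they are isomorphic. Hence $V$ has a smooth antiunitary automorphism $C$ exchanging $L_{-x}$ and $L_x$. It is fibrewise antiholomorphic and matches the centres of the blow-ups. It therefore lifts to a diffeomorphism
$$C:X_{\rm in}\to X'_{\rm in}.$$

Since $c$ is even, $C$ preserves the fibre orientation. By Lemma 2.2 and stability, $C$ is homotopic through orthogonal automorphisms of $V$ to $\mathrm{id}\oplus\gamma$. Since $2\gamma=0$, property 1 shows that $C\circ\Gamma$ is fibre homotopic to the identity on $S(V)$.

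Define $h:X\to X'$ by $C\circ\Gamma$ on $X_{\rm in}$, by this homotopy on the shell, and by the identity on $X_{\rm out}$. Then $h$ is a fibre homotopy equivalence over $Z$.

### The homeomorphism when $m=8$

We use the following facts from surgery theory [KS, MM].

- For $i>0$, the surgery obstruction identifies $\pi_i(G/\mathrm{Top})$ with $\mathbb Z,0,\mathbb Z/2,0$ for $i\equiv0,1,2,3\pmod 4$.
- For $i\equiv2\pmod4$, a class $k_i\in H^i(G/\mathrm{Top};\mathbb Z/2)$ detects this homotopy group.
- A homotopy equivalence of closed simply connected manifolds of even dimension at least $6$ is homotopic to a homeomorphism if its normal invariant is trivial.

For a finite complex with only even cells, the Atiyah–Hirzebruch spectral sequence for maps to $G/\mathrm{Top}$ collapses. So an essential map has a well-defined nonzero *leading term* in $H^i(-;\pi_i(G/\mathrm{Top}))$, where the $i$-skeleton is the first on which it is essential. For $i\equiv2\pmod4$, the leading term is the pull-back of $k_i$.

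This applies to the inner and outer pieces and to their fibres, which are simply connected with free homology concentrated in even degrees.

*Step 1: the normal invariant of $\Gamma$ is trivial.* Let $A$ be the fibre of $X_{\rm in}\to Z$. We may assume that $\Gamma$ is the identity outside $D^{16}\times A$ for a disc $D^{16}\subset Z$. Its normal invariant is then pulled back from a class
$$\mathfrak n\in[S^{16}\wedge A_+,G/\mathrm{Top}].$$
This class depends additively on $\gamma'$, by stacking discs, so it has finite order.

Suppose $\mathfrak n\ne0$. Its leading term is torsion, so it equals $\mathfrak n^*k_i\ne0$ for some $i\equiv 2\pmod 4$. This class is nonzero on $[S^{16}]\times y$ for some $y\in H_*(A;\mathbb Z/2)$.

By property 3, all Stiefel–Whitney numbers of the singular manifold $\gamma':S^{16}\to F_\ell$ vanish. So $\gamma'$ extends over a compact manifold $\mathcal W$, possibly nonorientable, with boundary $S^{16}$. The extension defines a self-equivalence of $\mathcal W\times(A,\partial A)$. Its normal invariant extends the pull-back of $\mathfrak n$ to $S^{16}\times A$. But $[S^{16}]\times y$ is zero in the mod 2 homology of $\mathcal W\times A$, a contradiction.

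*Step 2: the normal invariant of $h$ is trivial.* Suppose it has a nonzero leading term $o$, of degree $i$. By Step 1 and the construction of $h$, the class $o$ vanishes on $X'_{\rm in}$ and on $X'_{\rm out}$.

For $I\subset\{1,\dots,m\}$, let $X'_I$ be the part of $X'$ over the coordinate subproduct $(\mathbb CP^1)^I\subset Z$. The Mayer–Vietoris boundaries of the classes $[X_I']$ form a basis of $H_{\rm odd}(S(V))$. So these classes, together with the homology of the two pieces, generate $H_*(X')$. Hence $o[X'_I]\neq0$ for some $X'_I$ of real dimension $i$.

The normal invariant restricted to this $X'_I$ factors through the top cell, so its surgery obstruction is $o[X_I']\neq0$. However, it is the normal invariant of the homotopy equivalence $h:X_I\to X_I'$. This contradiction completes the proof of Proposition 3.1. ∎

## 4. What a homeomorphism forces

Let $\zeta$ be a stable vector bundle over a space $B$. A *$\zeta$-structure* on a closed topological manifold is a map to $B$ together with a stable isomorphism from the tangent microbundle to the pull-back of $\zeta$. Write $\Omega_d(B;\zeta)$ for the bordism group.

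For $d\ge5$, topological transversality and smoothing theory [KS] identify this group with its smooth version, and every representative is smoothable. The group is $\pi_d$ of the Thom spectrum of $\operatorname{rk}\zeta-\zeta$. It therefore depends only on the stable spherical fibration of $\zeta$ over the $(d+2)$-skeleton of $B$.

Fix $N\geq1$. Put $d=2m+2N$, and let $\xi=\mathcal O(1)^{\oplus(N+1)}$ over $\mathbb CP^\infty$. On $\mathbb CP^N$ this is the stable tangent bundle. Taking the transverse preimage of a point, with its induced framing, defines
$$q:\Omega_d(\mathbb CP^N;\xi)\to\pi^s_{2m}.$$

**Proposition 4.1.** Let $r$ be large in terms of $m$ and $N$, and let $g:X'\to X$ be a homeomorphism. Then there are $\alpha_+,\alpha_-\in\Omega_d(\mathbb CP^N;\xi)$ such that:

1. Each $\alpha_s$ is represented by a $\xi$-structure over the projection $Z\times\mathbb CP^N\to\mathbb CP^N$. If $g$ is a diffeomorphism, this structure is a stable vector bundle isomorphism for the standard smooth structure.
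2. Each $\alpha_s$ maps to zero in $\Omega_d(\mathbb CP^\infty;\xi)$.
3. $q(\alpha_+)+q(\alpha_-)=j$.

*Proof.* Fix a sum $\mathbb C^{N+1}$ of trivial summands of $V$. In Steps 1–3 we also fix $s$, and write $a=a_s$, $p=p_s$ and $\varepsilon=\varepsilon_s$. Let $\Lambda\subset H^2(X)$ be the span of $a_{-s},e_+,e_-$, and put $\tau=a_{-s}-e_+-e_-$.

*Step 1: a submanifold cut out by a section.* Write $V=L_{-p}\oplus\mathbb C^{N+1}\oplus W$, where the first summand defines $Z_s$. Inside $P_s$ consider
$$S=P(\mathbb C^{N+1})=Z\times\mathbb CP^N\ \subset\ H=P(\mathbb C^{N+1}\oplus W).$$
These miss both centres, so we regard them as submanifolds of $X$. The classes in $\Lambda$ vanish on $H$.

Call a bundle on $X$ a *cutting bundle* if it has the form
$$E=L_{sa}\oplus L_{a-p}\oplus R,\qquad R|_H\cong W\otimes L_a.$$
Such a bundle has a transverse section with zero set $S$, constructed as follows. On $Y$, take the canonical section of $L_{sa}$ vanishing on $P_s$. Extend the $L_{-p}$-coordinate on $P_s$ to a smooth section of $L_{a-p}$. Pulled back to $X$, these two sections cut out $H$. Then extend the $W$-coordinate on $H$ to a smooth section of $R$.

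The derivative along $S$ is block triangular with complex linear diagonal blocks. Up to homotopy, it therefore identifies the normal bundle of $S$ with $E|_S$ complex linearly.

*Step 2: choosing the cutting bundle.* Let $B=(\mathbb CP^\infty)^3$ and $B_0=(\mathbb CP^\infty)^2\times\mathrm{pt}$. Let $M$ be the order of the finite group of stable spherical fibrations over the $(d+2)$-skeleton of $B/B_0$. It depends only on $d$. Assume $r\ge(N+6)M+N+2$.

Let $R_0$ be the sum of the line bundles in (1) indexed by the summands of $W$, and let $E_0$ be the resulting cutting bundle. Write $\equiv$ for equality in $K(X)$ modulo integers. By (1),
$$\begin{aligned}T^vX-E_0-(N+1)L_a\equiv{}&(N+1)L_a(L_\tau-1)+L_{a-p}(L_{\tau+e_s}-1)\\&+L_{sa}(L_{-e_s}-1)+(L_{e_s}-1)\\&+(L_{-sa_{-s}-e_{-s}}-1)+(L_{e_{-s}}-1).\end{aligned}$$

If $y_1y_2=0$, then $L_{y_1}(L_{y_2}-1)=L_{y_2}-1$. By (2), we have $aa_{-s}=ae_{-s}=(a-p)e_s=0$. So the right side can be written as
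$$\sum_{i=1}^{N+6}L_{a+w_i}(L_{\lambda_i}-1),\qquad \lambda_i\in\Lambda,\quad w_i\in\{0,-p,(s-1)p\}\subset\{0,-x,-2x\}.$$

For each $i$, replace $M$ summands $L_{a+w_i+\tau}$ of $R_0$ by
$$L_{a+w_i+\lambda_i}\oplus L_{a+w_i}^{\oplus(M-1)}.$$
Our assumption on $r$ provides enough summands. The restriction to $H$ is unchanged, so we obtain a cutting bundle $E$. It satisfies
$$T^vX-E\equiv(N+1)L_a+M\sum_iL_{a+w_i}(L_\tau-1).$$

Let $u:X\to B$ classify $(a,x,\tau)$, and pull $\xi$ back from the first factor of $B$. We have obtained a stable complex isomorphism
$$T^vX\cong E\oplus u^*(\xi+\Theta),\tag{3}$$
where $\Theta$ is $M$ times a class pulled back from $\widetilde K(B/B_0)$.

By the choice of $M$, the trivialization of $\Theta$ over $B_0$ extends over the $(d+2)$-skeleton of $B$ as a trivialization of spherical fibrations. Consequently the projection to the first factor factors as
$$\Omega_d(B_0;\xi)\longrightarrow\Omega_d(B;\xi+\Theta)\longrightarrow\Omega_d(\mathbb CP^\infty;\xi).\tag{4}$$

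By (3), the zero set $S$ has a $(\xi+\Theta)$-structure. It consists of the framing of $Z$ and the unique stable complex isomorphism $T^vS\cong u^*(\xi+\Theta)|_S$. Up to homotopy, $u|_S$ does not depend on the second factor $\mathbb CP^1$ of $Z$. By uniqueness, neither does that isomorphism. So $S$ with its structure is a product with a framed $2$-sphere, which bounds. Thus
$$[S]=0\quad\text{in }\Omega_d(B;\xi+\Theta).\tag{5}$$

*Step 3: transport by $g$.* Let $E'$ be $g^*E$ if $\varepsilon=1$, and its conjugate if $\varepsilon=-1$. By Lemma 2.1,
$$E'=L_{sa'}\oplus L_{a'-p'}\oplus R',\qquad R'|_{H'}\cong W''\otimes L_{a'},$$
where $W''$ is the sum of the $L_{\varepsilon\psi(v_i)}$ over the summands of $W$. Since $m$ is even and $\psi(z)=z$,
$$\operatorname{ch}W''=c+z-(N+1)-e^{-p'}=\operatorname{ch}W'.$$
We are in the stable range, so $W''\cong W'$. Thus $E'$ is a cutting bundle for $S'\subset X'$.

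As real bundles, $E'=g^*E$. The homeomorphism $g$ induces an isomorphism of microbundles $Dg:TX'\to g^*TX$. Together with (3), it gives a $(\xi+\Theta)$-structure on the zero set of any transverse section of $E'$.

By transversality, the bordism class of this zero set is independent of the section. One section has zero set $g^{-1}(S)$, and another has zero set $S'$. So (5) gives $[S']=0$.

On $S'=Z\times\mathbb CP^N$, the map $u\circ g$ classifies $(\varepsilon a',\psi(x),0)$. Homotope it into $\mathbb CP^N\times\mathbb CP^\infty\subset B_0$. We can take its first component to be the projection, followed by conjugation if $\varepsilon=-1$.

This first component, with the induced structure, defines $\alpha_s$. Assertion 1 follows, after reparametrizing $S'$ by conjugation on $\mathbb CP^N$ if necessary. Assertion 2 follows from (4).

*Step 4: comparing the two signs.* Fix a summand $\mathbb C\subset\mathbb C^{N+1}$. The closure of $Z\times(\mathbb C\setminus0)$ in $X'$ is a family $Z\times\mathbb CP^1$ of sections of $X'\to Z$. It contains $Z_0$. For each $s$, it also contains a fibre of the map $S'\to\mathbb CP^N$ used in Step 3.

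Let $Z_1$ be a member of this family, with complex normal bundle $\mathcal N$. By Lemma 2.1, both $\mathcal N$ and $g^*T^vX|_{Z_1}$ have Chern character $c+z$. Choose a linear isomorphism $\phi_1$ and an antilinear isomorphism $\phi_{-1}$ from $g^*T^vX|_{Z_1}$ to $\mathcal N$. Each is unique up to homotopy. The stable composite
$$TZ_1\oplus\mathcal N=TX'|_{Z_1}\xrightarrow{Dg}g^*TX|_{Z_1}\cong g^*T^vX|_{Z_1}\xrightarrow{\phi_\varepsilon}\mathcal N\tag{6}$$
frames $Z_1$. Its class $f_\varepsilon\in\pi^s_{2m}$ does not depend on $Z_1$, because the family is connected.

By Lemma 2.2, the two framings differ by $\gamma$ on a disc, up to a constant reflection. Hence $f_1+f_{-1}=j$.

Now take $Z_1$ to be the fibre of $S'\to\mathbb CP^N$ for the sign $s$. The framing that defines $q(\alpha_s)$ is (6), with the last arrow replaced by the stable composite
$$g^*T^vX|_{Z_1}\cong g^*E|_{Z_1}=E'|_{Z_1}\cong\mathcal N.$$
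The first map is complex linear, since it comes from (3) and a complex trivialization of $(u\circ g)^*(\xi+\Theta)$ on $Z_1$. The last map is complex linear by Step 1, since $\mathcal N=E'|_{Z_1}\oplus\mathbb C^N$. The middle map is linear if $\varepsilon_s=1$ and antilinear if $\varepsilon_s=-1$. Constant automorphisms of trivial summands affect only the sign of the framed class.

Therefore $q(\alpha_s)=f_{\varepsilon_s}$. Since $\varepsilon_+=-\varepsilon_-$, assertion 3 follows. ∎

## 5. Proof of Theorem A

Let $[\mathbb CP^N]\in\Omega_{2N}(\mathbb CP^\infty;\xi)$ be the standard class.

**Lemma 5.1.** For all large $N$, multiplication by $[\mathbb CP^N]$ is injective on $\pi^s_{16}$.

*Proof.* Pulling back the circle bundle $\mathbb RP^\infty\to\mathbb CP^\infty$ defines a $\pi_*^s$-linear map of bordism groups. It sends $[\mathbb CP^N]$ to a class
$$b_N\in\pi_{-1}(\mathbb RP^\infty_{-2N-2})$$
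represented by $\mathbb RP^{2N+1}\subset\mathbb RP^\infty$. Here $\mathbb RP^\infty_{-k}$ is the Thom spectrum of $-k$ times the tautological line bundle.

The classes $b_N$ are nonzero in mod 2 homology. They are compatible under the collapse maps, which correspond to taking hyperplane sections.

Lin's theorem [L] states that $\operatorname{holim}_k\mathbb RP^\infty_{-k}$ is the 2-completion of $S^{-1}$. The homotopy groups of the terms $\mathbb RP^\infty_{-2N-2}$ in degrees at least $-1$ are finite, so no $\lim^1$ terms occur. Thus $(b_N)$ is an element of $\pi_{-1}(S^{-1})^\wedge_2=\mathbb Z_2$. It is not divisible by $2$, so it is a unit.

Hence each nonzero $\theta$ in the finite 2-group $\pi_{16}^s$ satisfies $\theta b_N\ne0$ for all large $N$. ∎

Take $m=8$ and an **even** $N$ as in Lemma 5.1. Then take $r$ large enough for Propositions 3.1 and 4.1. By Proposition 3.1, $X$ and $X'$ are homeomorphic.

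Since $N$ is even, $\mathbb CP^N$ has a filtration whose quotients $\mathbb CP^{2i}/\mathbb CP^{2i-2}$ are stably even suspensions of the cone $C\eta$. Wood's equivalence $KO\wedge C\eta\simeq KU$ and the vanishing of $K^{-1}(Z)$ give
$$KO^{-1}(Z\times\mathbb CP^N)=KO^{-1}(Z).$$
So every smooth $\xi$-structure over the projection $Z\times\mathbb CP^N\to\mathbb CP^N$ is the product of a framing of $Z$ and the standard structure on $\mathbb CP^N$.

Suppose $X$ and $X'$ were diffeomorphic. The classes of Proposition 4.1 would then satisfy $\alpha_s=q(\alpha_s)\cdot[\mathbb CP^N]$. They vanish over $\mathbb CP^\infty$, so Lemma 5.1 gives $q(\alpha_+)=q(\alpha_-)=0$. This contradicts $j\ne0$. ∎

## 6. Proof of Theorem B

Take $m=4$, $N=3$ and $r$ large, so that $d=14$. By Proposition 3.1, $X$ and $X'$ are homotopy equivalent.

In terms of stunted projective spectra, $\Omega_{14}(\mathbb CP^3;\xi)=\pi_6(\mathbb CP^{-1}_{-4})$, and $q$ is the collapse onto the top cell $S^{-2}$. The cofibration $\mathbb CP^{-1}_{-4}\to\mathbb CP^\infty_{-4}\to\mathbb CP^\infty_+$ gives an exact sequence
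$$\pi_7^s(\mathbb CP^\infty_+)\xrightarrow{\ \partial\ }\Omega_{14}(\mathbb CP^3;\xi)\longrightarrow\Omega_{14}(\mathbb CP^\infty;\xi).\tag{7}$$

We use these facts from [T]: $\pi_4^s=\pi_5^s=0$; the Toda bracket $\langle\nu,\eta,\nu\rangle$ is $\{\bar\nu\}$; and $\eta\sigma,\bar\nu$ form a basis of $\pi_8^s=(\mathbb Z/2)^2$.

**Generators.** The first group in (7) is generated by two classes. One is $\sigma_0$, given by $\sigma$ on the $0$-cell. The other is the class $\tilde\nu\in\pi_7^s(\mathbb CP^2)$ that projects to $\nu$ on the $4$-cell.

Indeed, in the Atiyah–Hirzebruch spectral sequence the $2$-cell contributes $\pi_5^s=0$. The class $\eta$ on the $6$-cell is killed, because $Sq^2y^3=y^4$ for the generator $y\in H^2(\mathbb CP^\infty;\mathbb Z/2)$.

**The values of $q$.** The map $q\partial$ is the connecting map of $S^{-2}\to\mathbb CP^\infty_{-1}\to\mathbb CP^\infty_+$. We have $Sq^2y^{-1}=y^0$ and $Sq^4y^{-1}=y$. So the connecting map is $\eta$ on the $0$-cell and an odd multiple of $\nu$ on the $2$-cell. Since the $4$-cell of $\mathbb CP^2$ is attached by $\eta$, we get
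$$q\partial\sigma_0=\eta\sigma,\qquad q\partial\tilde\nu=\langle\nu,\eta,\nu\rangle=\bar\nu.\tag{8}$$

**The Kervaire invariant.** A *Wu structure* on a manifold is a trivialization of its Wu class $v_8$. Brown [Br], extending Browder [Bd], defines a homomorphism $\kappa$ from the bordism group of $14$-manifolds with Wu structure to $\mathbb Z/8$. It is the Arf–Brown invariant of a quadratic refinement of the cup product on $H^7(-;\mathbb Z/2)$, and has these properties:

- It vanishes when $H^7(-;\mathbb Z/2)=0$.
- It takes values in $\{0,4\}$ on orientable manifolds, since $v_7=0$ there.
- On framed manifolds it is $4$ times the Kervaire invariant. In particular, $\kappa(\sigma^2)=4$.

We have $w(\xi)=1+y^4$, so $v_8(\xi)=y^4$. Choose a trivialization of this class over $\mathbb CP^3$. It defines $\kappa$ on $\Omega_{14}(\mathbb CP^3;\xi)$. We claim that
$$\kappa(\partial\sigma_0)=4.\tag{9}$$

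The class $\partial\sigma_0$ is $\sigma$ times the $\xi$-manifold $S^7\to\mathbb CP^3$ that bounds the top cell of $\mathbb CP^4$. There are two Wu structures on $S^7$, and exactly one extends over $D^8$.

The structure induced from $\mathbb CP^3$ does not extend, since $y^4\ne0$ on $\mathbb CP^4$. The structure induced by a framing of $S^7$ representing $\sigma$ does not extend either, since $\kappa(\sigma^2)\ne0$. So these two structures agree, and $\kappa(\partial\sigma_0)=\kappa(\sigma^2)$. This proves (9).

**Conclusion.** Suppose $X$ and $X'$ were homeomorphic, and let $\alpha=\alpha_++\alpha_-$ be given by Proposition 4.1. Since $H^7(Z\times\mathbb CP^3;\mathbb Z/2)=0$, we have $\kappa(\alpha)=0$.

By (7), $\alpha=k\,\partial\sigma_0+l\,\partial\tilde\nu$ for some integers $k,l$. Since $q(\alpha)=j=\eta\sigma$, equation (8) forces $k$ to be odd and $l$ to be even. Then (9) gives $\kappa(\alpha)=4$, a contradiction. ∎
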